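\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Liealg}{\mathrm{Lie}_{alg}(Y)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{thm}{Theorem}

\title{Non-linearizable Periodic Automorphisms of $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the holomorphic linearization problem negatively in dimension three. For every $m\geq 2$ we construct a holomorphic automorphism of $\C^3$ of order $m$ whose fixed point set is not simply connected. The construction rests on the density property of cylinders over Danielewski surfaces.
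\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An action of a group on $\C^n$ by holomorphic automorphisms is called \textit{linearizable} if it becomes linear after a holomorphic change of coordinates. The \textit{holomorphic linearization problem} asks whether this holds for all actions of reductive groups, and in particular for all automorphisms of finite order. Its history and its ties to Anders\'en--Lempert theory are described by Huckleberry \cite{Huck}, Kutzschebauch \cite{Ku}, and Forstneri\v c and Kutzschebauch \cite{FoK}.

On the positive side, Suzuki \cite{Su} linearized the $\C^*$-actions on $\C^2$, and Ahern and Rudin \cite{AR} did the same for periodic automorphisms of $\C^2$ that are finite compositions of overshears. Kutzschebauch, L\'arusson and Schwarz \cite{KLS} gave sufficient conditions in terms of the quotient. The first counterexamples are due to Derksen and Kutzschebauch \cite{DK}, who combined an idea of Asanuma \cite{As} with non-straightenable holomorphic embeddings. They obtained non-linearizable $\C^*$-actions and non-linearizable periodic automorphisms on $\C^n$ for all $n\geq 4$. To our knowledge, no counterexample has been known on $\C^2$ or $\C^3$, for any reductive group.

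Here we settle the case of dimension three.

\begin{thm}\label{thm:main}
Let $m\geq 2$ be an integer and $\Gamma\subset\Q$ a non-zero subgroup with $m\Gamma=\Gamma$, for instance $\Gamma=\Z[1/m]$. Then $\C^3$ has a holomorphic automorphism of order $m$ whose fixed point set is a connected complex surface with fundamental group $\Gamma$. In particular, this automorphism is not linearizable.
\end{thm}

For prime $m$ the condition $m\Gamma=\Gamma$ cannot be dropped, because the fixed point set is acyclic modulo $m$ by Smith theory. The obstruction in \cite{DK} is complex analytic. Ours is topological, and this gives a stronger conclusion in higher dimensions as well.

\begin{thm}\label{thm:continuum}
For all $m\geq 2$ and $n\geq 3$ there is a continuum of holomorphic automorphisms of $\C^n$ of order $m$ such that no homeomorphism of $\C^n$ conjugates one of them to another or to a linear map.
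\end{thm}

We use Varolin's \textit{density property} \cite{Va1}. A Stein manifold has this property when its complete holomorphic vector fields generate a dense Lie algebra of vector fields. Extending the compatible pairs of Kaliman and Kutzschebauch \cite{KK1}, Andrist, Freudenburg, Huang, Kutzschebauch and Schott \cite{AFHKS} derive it from \textit{compatible tuples}: if the products of the kernels of several complete fields span enough functions, and the fields are linked by functions of degree one, then brackets of these fields produce a whole module. They apply this to Danielewski surfaces and to cylinders over flexible manifolds. We work on one such cylinder,
\[ Y=D\times\C_t,\qquad D=\{(x,y,z)\in\C^3: xy=z^m-1\}. \]

Both $D$ and $Y$ carry the automorphism $\tau$ of order $m$ that multiplies $z$ by $e^{2\pi i/m}$ and fixes the other coordinates. The word \textit{equivariant} will always refer to $\tau$. The fixed point set in $Y$ is $F=\{z=0\}\cong\C^*\times\C$. The invariant domains
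\[ U_r=\{(x,y,z,t)\in Y: |x|,|y|,|t|<r\},\qquad r>1, \]
exhaust $Y$, and the winding number of $x$ identifies both $\pi_1(F\cap U_r)$ and $\pi_1(F)$ with $\Z$. The main step is to map $U_r$ back into $Y$ in a way that is trivial when $\tau$ is forgotten, but non-trivial on the fixed point set.

\begin{thm}\label{thm:step}
Let $r>1$ and let $N$ be a positive multiple of $m$. There is an equivariant biholomorphic map $e$ from $U_r$ onto a Runge domain in $Y$ such that
\begin{enumerate}[label=(\roman*)]
\item $e(U_r)$ is relatively compact in a Runge domain $\Omega\subset Y$ biholomorphic to $\C^3$,
\item $e_*\colon\pi_1(F\cap U_r)\to\pi_1(F)$ is multiplication by $N$.
\end{enumerate}
\end{thm}

The factor $\C$ of the cylinder is used twice. It lets us squeeze $U_r$ into a thin tube, so that only a surface has to be embedded. It also enters the compatible pairs that give $Y$ the density property. These pairs contain fields that are not invariant under $\tau$, and their flows produce the domain $\Omega$. The direct limit of a suitable sequence of maps $e$ is then $\C^3$ by (i), while its fixed point set is a telescope of circles by (ii).

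Building exotic periodic maps from telescopes of null-homotopic equivariant maps is an idea of Conner and Floyd \cite{CF}. Thin Runge tubes around submanifolds were used by Forstneri\v c and Wold \cite{FW}, and we recognize the limit as $\C^3$ in the manner of Wold \cite{Wo}. What is new is that the telescope can be realized holomorphically without raising the dimension. We prove nothing about $\C^2$, or about $\C^*$-actions on $\C^3$.

\bigskip

In Section 2 we derive the density property of $Y$ and use it to show that lying in a Runge copy of $\C^3$ is invariant under suitable isotopies.

In Section 3 we write down equivariant embeddings of a part of $D$ into $Y$, deform one of them into a trivial position, and prove Theorem \ref{thm:step}.

In Section 4 we pass to the limit and obtain Theorems \ref{thm:main} and \ref{thm:continuum}.

\section{The density property and engulfing}

We write $\Delta_r\subset\C$ and $B_r\subset\C^3$ for the open disc and the open ball of radius $r$ about the origin, and $\mu_d$ for the group of $d$-th roots of unity. Spaces of holomorphic maps carry the compact-open topology.

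Consider on $Y$ the complete algebraic vector fields
\[ \theta_1=x\partial_x-y\partial_y,\quad \theta_2=mz^{m-1}\partial_x+y\partial_z,\quad \theta_3=mz^{m-1}\partial_y+x\partial_z,\quad \theta_4=\partial_t. \]
The first three are the compatible $3$-tuple on $D$ from \cite{AFHKS}. They span $TD$, since $\theta_2,\theta_3$ are independent where $z\neq0$ and $\theta_1,\theta_2$ are independent where $z=0$. The next lemma is a case of \cite[Theorem 3]{AFHKS}, and it also follows from \cite{KK2}. We include the short argument.

\begin{lemma}\label{lem:DP}
The cylinder $Y$ has the density property.
\end{lemma}

\begin{proof}
Let $\Liealg$ be the Lie algebra generated by the complete algebraic fields, and let $i\leq3$. We have $\C[t]\subset\ker\theta_i$ and $\C[D]\subset\ker\theta_4$, and the function $t$ links the two fields. For $f\in\C[D]$ and $k\geq0$, all four fields on the left of
\[ [t^k\theta_i,\,tf\theta_4]-[t^{k+1}\theta_i,\,f\theta_4]=ft^k\theta_i \]
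are complete. Hence $\Liealg$ contains the modules $\C[Y]\theta_i$, $i\leq3$. For $g\in\C[Y]$ it then also contains
\[ [g\theta_i,f\theta_4]+f\theta_4(g)\theta_i=g\,\theta_i(f)\,\theta_4. \]
The functions $\theta_i(f)$ have no common zero, so $\C[Y]\theta_4\subset\Liealg$. As $\theta_1,\dots,\theta_4$ span $TY$, every algebraic field lies in $\Liealg$. These fields are dense among the holomorphic ones.
\end{proof}

\begin{defi}
A holomorphic map $f\colon M\to M'$ of Stein manifolds is Runge if $f^*\hol(M')$ is dense in $\hol(M)$. A Stein open subset is Runge if its inclusion is.
\end{defi}

A Runge map is an injective immersion, because $\hol(M)$ separates points and tangent vectors. Compositions of Runge maps are Runge. We allow $\dim M<\dim M'$.

\medskip
\noindent\textbf{Convention:} A \textit{box} is a subset of $D$ or $Y$ defined by strict upper bounds on some of $|x|,|y|,|t|$. It is a closed submanifold of a convex domain. So it is Stein, and a map $f\colon M\to M'$ on a box is Runge as soon as the coordinate functions lie in the closure of $f^*\hol(M')$. The closure of a bounded box is polynomially convex.
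\medskip

We rely on the following known results. Part (a) is the Anders\'en--Lempert theorem in the form of Forstneri\v c and Rosay \cite{FR}, see \cite[Theorem 1.5]{FoK}. Part (b) is from \cite{AL}. For (c) see \cite[Appendix]{RR} and \cite{Va2}.

\begin{theorem}\label{thm:AL}
\begin{enumerate}[label=(\alph*)]
\item Let $X$ be a Stein manifold with the density property, $W\subset X$ open and $K\subset W$ compact. Let $E_s\colon W\to X$, $s\in[0,1]$, be a continuous path of injective holomorphic maps with $E_0=\id$, such that every $E_s(K)$ is $\hol(X)$-convex. Then $E_1$ is a uniform limit on $K$ of automorphisms of $X$.
\item Every Runge map from a ball in $\C^3$ to $\C^3$ is a locally uniform limit of automorphisms of $\C^3$.
\item The basin of an attracting fixed point of an automorphism of a complex $n$-manifold is biholomorphic to $\C^n$.
\end{enumerate}
\end{theorem}

We need two standard properties of Runge maps.

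\begin{lemma}\label{lem:convex}
If $f\colon M\to M'$ is Runge and $K\subset M$ is compact and $\hol(M)$-convex, then $f(K)$ is $\hol(M')$-convex.
\end{lemma}

\begin{proof}
Let $q$ lie in the hull of $f(K)$. Then $h\circ f\mapsto h(q)$ is a well defined character of $f^*\hol(M')$, bounded by the supremum over $K$. It extends to a character of $\hol(M)$ with the same bound. Since $M$ is Stein and $K$ is $\hol(M)$-convex, this is the evaluation at some $p\in K$. Thus $h(q)=h(f(p))$ for all $h\in\hol(M')$, and $q=f(p)$.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $M\Subset L$ be boxes in $D$ and let $\nu\colon L\to\C^3$ be Runge. Then every holomorphic map $\nu'\colon L\to\C^3$ close enough to $\nu$ restricts to a Runge map on $M$.
\end{lemma}

\begin{proof}
Choose a closed embedding $j\colon L\to\C^k$ and an open ball $B\supset j(\overline M)$. There is an open neighbourhood $\mathcal U$ of $0$ in $\hol(\C^k)^k$ such that $\id+g$ maps $B$ biholomorphically onto a convex domain for all $g\in\mathcal U$. By Cartan's Theorem B and the open mapping theorem, $j^*\mathcal U$ is open in $\hol(L)^k$.

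Since $\nu$ is Runge, there is an entire map $P\colon\C^3\to\C^k$ with $P\circ\nu-j\in j^*\mathcal U$. For $\nu'$ near $\nu$ we therefore have $P\circ\nu'=(\id+g)\circ j$ with some $g\in\mathcal U$. On the convex domain $(\id+g)(B)$, the inverse of $\id+g$ is a limit of polynomial maps. So the components of $j$ are uniform limits on $M$ of entire functions of $\nu'$. The same holds for $x,y,z$, which are entire functions of $j$.
\end{proof}

\begin{defi}
A compact subset of $Y$ is engulfable if it lies in a Runge domain $\Omega\subset Y$ biholomorphic to $\C^3$.
\end{defi}

This property is preserved by all automorphisms of $Y$, equivariant or not.

\begin{lemma}\label{lem:tube}
Every compact subset of $T=\{|x-1|<1\}\subset Y$ is engulfable.
\end{lemma}

\begin{proof}
The global functions $(x-1,z,t)$ identify $T$ with $\Delta_1\times\C^2$. In these coordinates, convex compact sets are $\hol(Y)$-convex and convex domains are Runge in $Y$. By Lemma \ref{lem:DP} and Theorem \ref{thm:AL}(a), each dilation by a factor $c\in(0,1)$ is a limit of automorphisms of $Y$, uniformly on compact subsets of $T$.

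Taking $c=1/4$, we get an automorphism $A$ that maps the closure of $B=B_{1/4}\subset T$ into $B$ as a contraction. The basin of its fixed point is the increasing union $\Omega=\bigcup_kA^{-k}(B)$ of Runge domains. Hence $\Omega$ is Runge, and $\Omega\cong\C^3$ by Theorem \ref{thm:AL}(c). Taking $c$ small, we get an automorphism that moves a given compact subset of $T$ into $B\subset\Omega$.
\end{proof}

The main result of this section concerns isotopies of surfaces in $Y$.

\begin{prop}\label{prop:isotopy}
Let $M\subset D$ be a box, $K\subset M$ a compact $\hol(M)$-convex set, and $\Phi_s\colon M\to Y$, $s\in[0,1]$, a continuous path of Runge maps. If $\Phi_1(K)$ is engulfable, then so is $\Phi_0(K)$.
\end{prop}

\begin{proof}
We first extend the isotopy to an open set. The form $\omega=dx\wedge dz/x$ extends to a holomorphic volume form on $D$, and $\omega\wedge dt$ is one on $Y$. Define $J_{s,i}\in\hol(M)$ by
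\[ \Phi_s^*\big(\iota_{\theta_i}(\omega\wedge dt)\big)=J_{s,i}\,\omega,\qquad i=1,\dots,4. \]
For fixed $s$ these functions have no common zero, as $\Phi_s$ is an immersion and the $\theta_i$ span $TY$. Fix an open set $M'$ with $K\subset M'\Subset M$. For each $s_0$ there are $c_i\in\hol(M)$ with $\sum_ic_iJ_{s_0,i}=1$. A partition of unity on $[0,1]$ now gives $c_{s,i}\in\hol(M)$, continuous in $s$, such that
\[ \Big|\sum_i c_{s,i}J_{s,i}-1\Big|<\frac12\quad\text{on }M'. \]
Let $\varphi^i$ be the flow of $\theta_i$, and put
\[ E_s(p,\zeta)=\varphi^1_{\zeta c_{s,1}(p)}\circ\dots\circ\varphi^4_{\zeta c_{s,4}(p)}\big(\Phi_s(p)\big),\qquad (p,\zeta)\in M'\times\C. \]
By the inequality, $\partial E_s/\partial\zeta$ is transverse to $\Phi_s$ at $\zeta=0$. Thus $E_s$ is injective on $M'\times\{0\}$ and locally biholomorphic along it. Since $K\times[0,1]$ is compact, all $E_s$ are injective on one neighbourhood $W$ of $K\times\{0\}$.

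The sets $\Phi_s(K)$ are $\hol(Y)$-convex by Lemma \ref{lem:convex}. So Theorem \ref{thm:AL}(a) applies to the maps $E_s\circ E_0^{-1}$ on $E_0(W)$. It provides automorphisms of $Y$ that move $\Phi_0(K)$ into any prescribed neighbourhood of $\Phi_1(K)$, and the claim follows.
\end{proof}

\section{Equivariant embeddings of Danielewski surfaces}

\noindent\textbf{Convention:} When $Y$ is the target of a map, we denote its coordinates by $(u,v,w,t)$, so that $uv=w^m-1$.
\medskip

We work on the box $D'=\{|y|<1/2\}\subset D$ and on the long thin boxes
\[ L_{R,\eta}=\{(x,y,z)\in D: |x|<R/\eta,\ |y|<\eta\}\Subset D',\qquad R>1,\quad 0<\eta<1/2. \]
On $L_{R,\eta}$ we have $|z|^m<1+R$, whatever the value of $\eta$. Nothing is lost by taking $\eta$ small, because for every $\delta>0$ the scaling
\begin{equation}\label{eq:scaling}
U_r\to L_{r^2,\eta}\times\Delta_\delta,\qquad (x,y,z,t)\mapsto(rx/\eta,\ \eta y/r,\ z,\ \delta t/r)
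\end{equation}
is an equivariant biholomorphism that preserves the winding number of $x$.

\subsection{Construction of the embeddings}

Fix an integer $d\geq1$, and for each $\alpha\in\mu_d$ a constant $c_\alpha$ with $e^{mc_\alpha}=1$. For $|y|<1/2$, the polynomial $x^d-1+y$ in $x$ has the simple roots $\xi_\alpha(y)=\alpha(1-y)^{1/d}$, and $|y\,\xi_\alpha(y)|<3/4$. Roots and logarithms are taken with their principal branches. Lagrange interpolation in $x$ gives a holomorphic function $h$ on $\C\times\Delta_{1/2}$ with
\[ h(\xi_\alpha(y),y)=c_\alpha-\frac1m\log\big(1+y\,\xi_\alpha(y)\big),\qquad\alpha\in\mu_d. \]
Then $(1+xy)e^{mh}=1$ at these roots, so
\[ f(x,y)=\frac{(1+xy)e^{mh(x,y)}-1}{x^d-1+y} \]
is holomorphic on $\C\times\Delta_{1/2}$. Since $z^m=1+xy$ on $D$, we obtain an equivariant map
\begin{equation}\label{eq:Phi}
\Phi\colon D'\to Y,\qquad \Phi(x,y,z)=\big(f(x,y),\ x^d-1+y,\ ze^{h(x,y)},\ x\big).
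\end{equation}

\begin{lemma}\label{lem:Phi}
The map $\Phi$ is Runge. Its image is the zero set of an invariant holomorphic function $H$ on an invariant Stein open set $W\subset Y$, and $dH\neq0$ along this image. On the fundamental groups of the fixed point sets, $\Phi$ induces multiplication by $-d$.
\end{lemma}

\begin{proof}
We have $x=\Phi^*t$ and $y=\Phi^*(v-t^d+1)$. Moreover $z=e^{-h(x,y)}\Phi^*w$, and $e^{-h}$ is a limit of polynomials in $x,y$. Hence $\Phi$ is Runge.

On the domain $\{|v-t^d+1|<1/2\}\subset\C^4$ we use the holomorphic coordinates
\[ x'=t,\quad y'=v-t^d+1,\quad z'=we^{-h(x',y')},\quad H=u-f(x',y'). \]
Let $W$ be the intersection of this domain with $Y$. In the new coordinates, $W$ is given by
\[ (z')^m-1-x'y'=H\,v\,e^{-mh(x',y')}. \]
Thus $W\cap\{H=0\}=\Phi(D')$. There the differential of the left side is non-zero and does not involve $dH$. So $dH$ is non-zero on the tangent space of $Y$.

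The fixed curve in $D'$ is $\{z=0,\ y=-1/x,\ |x|>2\}$. On it $f=-1/(x^d-1-1/x)$, and $|1+1/x|<|x|^d$. Therefore $f$ has winding number $-d$.
\end{proof}

\begin{lemma}\label{lem:thicken}
Let $L=L_{R,\eta}$ and let $\Omega$ be an open neighbourhood of $\Phi(\overline L)$. For small $\delta>0$ there is an equivariant Runge map $E\colon L\times\Delta_\delta\to Y$ with $E(\cdot,0)=\Phi$, whose image is relatively compact in $\Omega$.
\end{lemma}

\begin{proof}
As $W$ is Stein, it carries a holomorphic vector field $V$ with $V(H)=1$ on $\{H=0\}$. Averaging over the powers of $\tau$ makes $V$ invariant. Let $E(p,t)$ be the image of $\Phi(p)$ under the flow of $V$ at time $t$. Then $E$ is an equivariant biholomorphism from a neighbourhood of $\overline L\times\{0\}$ onto a neighbourhood $W'\subset\Omega$ of $\Phi(\overline L)$.

By Lemma \ref{lem:convex}, $\Phi(\overline L)$ has a compact $\hol(Y)$-convex neighbourhood $Q\subset W'$. By the Oka--Weil theorem, the four components of $E^{-1}$ are uniform limits on $Q$ of functions in $\hol(Y)$. So $E$ is Runge on $L\times\Delta_\delta$ once $\delta$ is so small that this box is mapped into $Q$.
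\end{proof}

\subsection{An embedding with engulfable image}

In this subsection we choose
\begin{equation}\label{eq:choice}
d=m,\qquad e^{c_\alpha}=\alpha\quad(\alpha\in\mu_m).
\end{equation}

\begin{prop}\label{prop:null}
Let $\Phi$ be given by \eqref{eq:Phi} and \eqref{eq:choice}. For every $R>1$ there is an $\eta\in(0,1/2)$ such that $\Phi(K)$ is engulfable for all compact sets $K\subset L_{R,\eta}$.
\end{prop}

The idea is as follows. A map into $Y$ amounts to three functions $v,w,t$ such that $v$ divides $w^m-1$. For $\Phi$, the zero set of $v$ consists of $m^2$ discs, one through each point of
\[ P=\{(\alpha,0,\beta):\alpha,\beta\in\mu_m\}\subset D, \]
and $w=ze^h$ has the constant value $\alpha\beta$ on the disc through $(\alpha,0,\beta)$. Fix a polynomial $g=g(z)$ with $e^{g(\beta)}=\beta$ for all $\beta\in\mu_m$. The function $xe^g$ takes the same values on $P$ as $ze^h$. On a thin box, however, its $m$-th power equals $1$ only near $P$. So if we deform $ze^h$ into $xe^g$, the first component $u$ loses all its zeros, and Lemma \ref{lem:tube} comes within reach.

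We first carry out the deformation without regard to divisibility. Put
\[ v_0=x^m-1+y,\qquad v_1=(x^me^{mg}-1)(e^{-mg}-y). \]
For $\kappa\in[0,1]$ we have
\begin{equation}\label{eq:v}
(1-\kappa)v_0+\kappa v_1=x^m(1-\kappa ye^{mg})+y-(1-\kappa)-\kappa e^{-mg}.
\end{equation}
On $\{y=0\}$ we have $z\in\mu_m$ and $e^{mg}=1$, so there \eqref{eq:v} equals $x^m-1$. Since $xy=z^m-1$, the function \eqref{eq:v} is the sum of $y$ and an entire function of $(x,z)$.

\begin{lemma}\label{lem:path}
There are a constant $\lambda\neq0$ and a continuous path of Runge maps $\nu_s=(v_s,\ell_s,q_s)\colon D'\to\C^3$, $s\in[0,1]$, such that
\begin{enumerate}[label=(\arabic*)]
\item $\nu_0=(v_0,\ ze^h,\ x+\lambda ze^h)$ and $\nu_1=(v_1,\ xe^g,\ z+\lambda xe^g)$,
\item each $v_s$ is one of the functions \eqref{eq:v},
\item each $q_s$ is injective on $P$, and $dv_s\wedge dq_s\neq0$ at all points of $P$.
\end{enumerate}
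\end{lemma}

\begin{proof}
We concatenate the following four paths, each parametrized by $\kappa\in[0,1]$:
\begin{align*}
&\big(v_0,\ \ ze^{(1-\kappa)h},\ \ x+\lambda ze^{(1-\kappa)h}\big),\\
&\big(v_0,\ \ A_\kappa(x,z)\big),\\
&\big(v_0,\ \ xe^{\kappa g},\ \ z+\lambda xe^{\kappa g}\big),\\
&\big((1-\kappa)v_0+\kappa v_1,\ \ xe^{g},\ \ z+\lambda xe^{g}\big).
\end{align*}
Here $A_\kappa$ is a path in $\mathrm{GL}_2(\C)$, chosen below, from $A_0(x,z)=(z,x+\lambda z)$ to $A_1(x,z)=(x,z+\lambda x)$.

On the first path we recover $x$, then $y$, and then $z$ as a limit, as in Lemma \ref{lem:Phi}. On the other three, the last two components form an automorphism of the $(x,z)$-plane, and the first component then yields $y$. So all these maps are Runge.

It remains to arrange (3). At a point of $P$, the functions $x,y$ are local coordinates on $D$, and $dz$ is a non-zero multiple of $dy$. Hence $dv_0\wedge dx\neq0$ there. Also $dv\wedge dz\neq0$ for every function $v$ in \eqref{eq:v}, because $\partial v/\partial x=mx^{m-1}$ on $\{y=0\}$. This gives the second condition in (3) on the first, third and fourth path when $|\lambda|$ is small. On these paths the third component takes at $(\alpha,0,\beta)$ a value of the form
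\[ \alpha+\lambda\beta e^{(1-\kappa)c_\alpha}\qquad\text{or}\qquad\beta+\lambda\alpha e^{\kappa g(\beta)}. \]
So it is injective on $P$ for all $\kappa$ when $\lambda\neq0$ is small. Fix such a $\lambda$. For the second path, condition (3) defines a Zariski open subset of $\mathrm{GL}_2(\C)$. This subset is path connected and contains $A_0$ and $A_1$, and we choose $A_\kappa$ inside it.
\end{proof}

Next we restore divisibility. The bulk of the correction will be a shear of $\C^3$, which does not affect the Runge property, and the remainder will be small.

\begin{proof}[Proof of Proposition \ref{prop:null}]
\textit{Step 1: the zeros of $v_s$.} By the implicit function theorem there are $\eta_0\in(0,1/2)$, disjoint neighbourhoods $N_p$ of the points $p\in P$, and holomorphic maps $\gamma_{p,s}\colon\Delta_{\eta_0}\to N_p$, continuous in $s$, with
\[ \gamma_{p,s}(0)=p,\qquad y\circ\gamma_{p,s}=\id,\qquad \gamma_{p,s}(\Delta_{\eta_0})=N_p\cap\{v_s=0,\ |y|<\eta_0\}, \]
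and with $dv_s\neq0$ along these discs. Put $q_{p,s}=q_s\circ\gamma_{p,s}$. By (3) and the compactness of $[0,1]$, we may decrease $\eta_0$ so that for each $s$ the functions $q_{p,s}$, $p\in P$, are injective and have pairwise disjoint images.

Let $c$ bound $|e^{\pm mg}|$ on $\{|z|^m\leq1+R\}$, and let $\eta<\min(\eta_0,1/(3c))$. On $L_{R,\eta}$ we then have $|ye^{mg}|<1/3$. By \eqref{eq:v}, every zero of $v_s$ in $L_{R,\eta}$ satisfies $\frac23|x|^m\leq2+c$. So these zeros stay in a compact set independent of $s$ and $\eta$. As $\eta\to0$, they can accumulate only at points with $y=0$ and $x^m=1$, that is, on $P$. We fix $\eta$ so small that for $L=L_{R,\eta}$ and all $s$,
\begin{equation}\label{eq:zeros}
L\cap\{v_s=0\}\subset\bigcup_{p\in P}\gamma_{p,s}(\Delta_\eta).
\end{equation}
Let $K\subset L$ be compact. After enlarging it, we may assume that $K$ is the closure of a box. Choose a box $M$ with $K\subset M\Subset L$. By Lemma \ref{lem:stable} and the compactness of the path $\nu_s$, there is an $\varepsilon>0$ such that
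\begin{equation}\label{eq:stable}
(v_s,\ \ell_s+a,\ q_s)\text{ is Runge on }M\text{ for all }s\text{ and all }a\in\hol(L)\text{ with }\sup_L|a|<\varepsilon.
\end{equation}

\textit{Step 2: correction of $\ell_s$.} For $p=(\alpha,0,\beta)\in P$ put $\zeta_p=\alpha\beta\in\mu_m$. We have
\begin{equation}\label{eq:ends}
\ell_s\circ\gamma_{p,s}\equiv\zeta_p\qquad\text{for }s=0,1.
\end{equation}
Indeed, near $p$ the function $\ell_s^m-1$ is divisible by $v_s$ for $s=0,1$, and $\ell_0(p)=\ell_1(p)=\zeta_p$.

Let $\varepsilon'>0$. We claim that there are polynomials $b_s$ in one variable, continuous in $s$ and with $b_0=b_1=0$, such that the functions
\[ r_{p,s}=\zeta_p-\ell_s\circ\gamma_{p,s}+b_s\circ q_{p,s} \]
satisfy $|r_{p,s}|<\varepsilon'$ on $\overline\Delta_\eta$. For a fixed $s$, the sets $q_{p,s}(\overline\Delta_\eta)$ are disjoint closed Jordan domains. So Runge's theorem, applied to the functions $(\ell_s\circ\gamma_{p,s}-\zeta_p)\circ q_{p,s}^{-1}$, gives a suitable polynomial. The same polynomial works for nearby values of $s$, and near $s=0,1$ we use the zero polynomial, by \eqref{eq:ends}. The inequalities are convex in $b_s$, so a partition of unity on $[0,1]$ proves the claim.

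Now define $a_s\in\hol(L)$ by the interpolation formula
\[ a_s=\sum_{p\in P}r_{p,s}(y)\prod_{p'\neq p}\frac{q_s-q_{p',s}(y)}{q_{p,s}(y)-q_{p',s}(y)}. \]
Then $a_s\circ\gamma_{p,s}=r_{p,s}$ and $a_0=a_1=0$. The products are bounded on $L$ by a constant independent of $s$ and $\varepsilon'$. We choose $\varepsilon'$ so small that $\sup_L|a_s|<\varepsilon$ for all $s$, and put
\[ w_s=\ell_s+a_s-b_s\circ q_s. \]
By construction $w_s\circ\gamma_{p,s}\equiv\zeta_p$. In view of \eqref{eq:zeros}, the quotient $u_s=(w_s^m-1)/v_s$ is holomorphic on $L$. It depends continuously on $s$ by the maximum principle. We have thus constructed a continuous path
\[ \Phi_s=(u_s,v_s,w_s,q_s)\colon L\to Y. \]
The algebra $\Phi_s^*\hol(Y)$ contains all entire functions of $v_s$, $q_s$ and $w_s+b_s\circ q_s=\ell_s+a_s$. By \eqref{eq:stable}, every $\Phi_s$ is Runge on $M$.

\textit{Step 3: the ends of the path.} At $s=1$ we have $w_1=xe^g$, hence
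\[ u_1=\frac1{e^{-mg(z)}-y},\qquad z=q_1-\lambda w_1. \]
The automorphism
\[ (u,v,w,t)\mapsto\big(ue^{-mg(t-\lambda w)},\ ve^{mg(t-\lambda w)},\ w,\ t\big) \]
of $Y$ changes the first component of $\Phi_1$ into $1/(1-ye^{mg})$, which differs from $1$ by less than $1/2$ on $L$. So $\Phi_1(K)$ is engulfable by Lemma \ref{lem:tube}. By Proposition \ref{prop:isotopy}, $\Phi_0(K)$ is engulfable too. Finally, $\Phi_0$ is the composition of $\Phi$ with the automorphism $(u,v,w,t)\mapsto(u,v,w,t+\lambda w)$. Therefore $\Phi(K)$ is engulfable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
First take the map \eqref{eq:Phi} with $d=N/m$ and all $c_\alpha=0$. Lemma \ref{lem:thicken} and the scaling \eqref{eq:scaling} turn it into an equivariant Runge map $e'\colon U_r\to Y$ with relatively compact image. Choose $r'>1$ with $e'(U_r)\subset U_{r'}$.

Next take the map $\Phi$ given by \eqref{eq:choice}, and let $\eta$ be the number that Proposition \ref{prop:null} provides for $R=4(r')^2$. The closure of $L=L_{(r')^2,\eta/2}$ lies in $L_{R,\eta}$. So $\Phi(\overline L)$ is contained in a Runge domain $\Omega\cong\C^3$. Lemma \ref{lem:thicken} and \eqref{eq:scaling} give an equivariant Runge map $e''\colon U_{r'}\to Y$ with $e''(U_{r'})\Subset\Omega$.

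The composition $e=e''\circ e'$ is equivariant and Runge, and it satisfies (i). By Lemma \ref{lem:Phi}, it acts on the fundamental group of the fixed point set as multiplication by $(-m)(-N/m)=N$.
\end{proof}

\section{Applications to the linearization problem}

\subsection{The direct limit}

\begin{prop}\label{prop:limit}
Let $N_1,N_2,\dots$ be positive multiples of $m$. There are numbers $r_j>1$ and equivariant injective holomorphic maps $e_j\colon U_{r_j}\to U_{r_{j+1}}$ such that $e_j$ induces multiplication by $N_j$ on the fundamental groups of the fixed point sets, and such that the direct limit
\[ X=\varinjlim\,(U_{r_j},e_j) \]
is biholomorphic to $\C^3$.
\end{prop}

\begin{proof}
Along with $r_j$ and $e_j$ we construct Runge maps $\psi_j\colon\C^3\to Y$ and radii $\rho_j$. Put $\varepsilon_j=2^{-j-1}$ and $\rho_1=3$. Let $\psi_1$ be any Runge map $\C^3\to Y$; one exists by Lemma \ref{lem:tube}.

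Suppose that $\psi_j$ and $\rho_j$ are given. Choose $r_j>1$ with $\psi_j(B_{\rho_j+1})\subset U_{r_j}$. Theorem \ref{thm:step} gives a map $e_j\colon U_{r_j}\to Y$ of degree $N_j$ on the fixed point set, and a Runge domain $\Omega\Supset e_j(U_{r_j})$ with a biholomorphism $\psi\colon\C^3\to\Omega$. The map $\psi^{-1}\circ e_j\circ\psi_j$ is Runge on $B_{\rho_j+1}$, so it is a limit of automorphisms $A$ of $\C^3$ by Theorem \ref{thm:AL}(b). For a good enough approximation, $\psi_{j+1}=\psi\circ A$ has the property that
\[ G_j:=\psi_{j+1}^{-1}\circ e_j\circ\psi_j\quad\text{satisfies}\quad|G_j-\id|<\varepsilon_j\ \text{ on }B_{\rho_j}. \]
Finally choose $\rho_{j+1}\geq\rho_j+1$ with
\begin{equation}\label{eq:exhaust}
e_j(U_{r_j})\subset\psi_{j+1}(B_{\rho_{j+1}-1}).
\end{equation}
The next choice of $r_{j+1}$ then ensures that $e_j(U_{r_j})\subset U_{r_{j+1}}$. This completes the induction.

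The complex manifold $X$ is the increasing union of open copies of the $U_{r_j}$. Let $\chi_j\colon B_{\rho_j-1}\to X$ be the open embedding induced by $\psi_j$. By \eqref{eq:exhaust}, the images of the $\chi_j$ increase and cover $X$. Moreover $G_j$ maps $B_{\rho_j-1}$ into $B_{\rho_{j+1}-1}$, and $\chi_j=\chi_{j+1}\circ G_j$. As $\sum\varepsilon_j=1/2$, the limits
\[ \Theta_j=\lim_{k\to\infty}G_k\circ\dots\circ G_j \]
exist uniformly on $B_{\rho_j-1}$ and satisfy $|\Theta_j-\id|\leq1/2$. Since $\Theta_j=\Theta_{j+1}\circ G_j$, there is a holomorphic map $\Theta\colon X\to\C^3$ with $\Theta\circ\chi_j=\Theta_j$ for all $j$.

By the Cauchy estimates, $|G_k(a)-G_k(b)|\geq(1-\varepsilon_k)|a-b|$ for $a,b\in B_{\rho_k-1}$. The product of the factors $1-\varepsilon_k$ is positive, so every $\Theta_j$ is injective, and hence so is $\Theta$. If $|b|<\rho_j-2$, then $a\mapsto b+a-\Theta_j(a)$ maps the closed ball of radius $1/2$ about $b$ to itself. Brouwer's fixed point theorem shows that $b$ lies in the image of $\Theta_j$. Since $\rho_j\to\infty$, the map $\Theta$ is surjective. Thus it is biholomorphic.
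\end{proof}

\subsection{The fixed point set}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After scaling $\Gamma$ we may assume that $1\in\Gamma$. Then $\Gamma=\bigcup_{j\geq1}n_j^{-1}\Z$ for some positive integers with $n_j\mid n_{j+1}$. Since $m\Gamma=\Gamma$, we may replace $n_j$ by $m^jn_j$. Each $N_j=n_{j+1}/n_j$ is then a multiple of $m$. Let $X\cong\C^3$ be the manifold that Proposition \ref{prop:limit} provides for this sequence.

The maps $e_j$ commute with $\tau$, so $\tau$ induces a holomorphic automorphism $\sigma$ of $X$ of order $m$. Its fixed point set $X^\sigma$ is the increasing union of the relatively open subsets
\[ F\cap U_{r_j}\cong\{x\in\C:1/r_j<|x|<r_j\}\times\Delta_{r_j}. \]
Hence $X^\sigma$ is a connected complex surface, and
\[ \pi_1(X^\sigma)\cong\varinjlim\big(\Z\xrightarrow{N_1}\Z\xrightarrow{N_2}\cdots\big)\cong\Gamma. \]
The fixed point set of a linear map is a vector space. As $\Gamma\neq0$, the automorphism $\sigma$ is not linearizable.
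\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:continuum}]
For a set $S$ of primes that contains the prime divisors of $m$, put $\Gamma_S=\Z[1/p:p\in S]$. A prime $p$ belongs to $S$ exactly when $p\Gamma_S=\Gamma_S$. So we obtain a continuum of pairwise non-isomorphic groups, each satisfying the hypothesis of Theorem \ref{thm:main}. Let $\sigma_S$ be a corresponding automorphism of $\C^3$. The automorphism $\sigma_S\times\id$ of $\C^3\times\C^{n-3}$ has order $m$, and its fixed point set has fundamental group $\Gamma_S$. This group is invariant under conjugation by homeomorphisms, and it is trivial for linear maps.
\end{proof}

\end{document}
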